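\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bT}{\mathbb T}
\newcommand{\bG}{\mathbb G}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fT}{\mathfrak T}
\newcommand{\hb}{\widehat{\mathfrak b}}
\newcommand{\htt}{\widehat{\mathfrak t}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\sH}{\mathsf H}
\newcommand{\lra}{\longrightarrow}
\newcommand{\alg}{\mathrm{alg}}
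\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\val}{val}
\begin{document}
\title{Hodge filtrations of automorphic forms without Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider an automorphic representation of a definite group of simply laced type, for instance $E_8$, which is unramified at a split prime $p$. Under genericity hypotheses, we show that the branches of the eigenvariety through it determine a crystalline representation of $\Gal_{\Q_p}$ with values in the dual group. No global Galois representation is used. For unitary groups we recover the expected representation, and we prove that the principal series split off from the singular translate of the Hecke eigenspace.
\end{abstract}
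\tableofcontents

\section{Introduction}

An algebraic automorphic representation $\pi$ of a reductive group should have a $p$-adic Galois representation, crystalline at $p$ if $\pi_p$ is unramified (\cite{BG}). For many groups this representation has not been constructed. One can still ask for an automorphic construction of its restriction to $\Gal_{\Q_p}$. The Satake parameter provides the Frobenius, and the infinitesimal character provides the Hodge--Tate weights. What is missing is the Hodge filtration, which for $E_8$ depends on $112$ parameters. In this paper we construct it from the eigenvariety, for generic $\pi$ on a definite group of simply laced type.

Let $\bG$ be a connected reductive group over $\Q$ with $\bG(\mathbb R)$ compact. Assume that $G:=\bG_{\Q_p}$ is split and simply laced, with simply connected derived group. We use the same letter for a group and its $\Q_p$-points. Fix opposite Borel subgroups $B=TN$ and $B^-$, with Weyl group $W$, simple roots $\alpha_i$ and simple reflections $s_i$. Fix $\theta\in X^*(T)$ with $\langle\theta,\alpha_i^\vee\rangle=1$ for all $i$. Let $E$ be a large finite extension of $\Q_p$, and let $\Pi$ be the space of locally analytic vectors in $\mathcal C(\bG(\Q)\backslash\bG(\mathbb A_f)/K^p,E)$, for a tame level $K^p$. It carries an action of the commutative algebra $\bT$ generated by the centre $Z(\fg)$ of the enveloping algebra and by the spherical Hecke operators at almost all primes.

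Let $\lambda$ be a dominant weight, $L(\lambda)$ the algebraic representation of highest weight $\lambda$, and $h:=\lambda+\theta$. Let $\phi$ be an unramified character of $T$, and put $\phi_w(t):=\phi(wtw^{-1})$. We assume that the $\phi_w$ are distinct and that $\phi(\alpha^\vee(p))\neq p$ for all roots $\alpha$. Let $\fm\subset\bT$ be a maximal ideal with residue field $E$ such that $\Pi[\fm]$ contains the irreducible representation
\[
\pi_{\alg}:=(\Ind_{B^-}^G\phi|\theta|^{-1})^\infty\otimes L(\lambda),
\]
say with multiplicity $m\geq1$. Put $\eta_w:=\phi_w|\theta|^{-1}\lambda$. For each $w\in W$, the pair $x_w:=(\fm,\eta_w\delta_B)$ is a point of the eigenvariety of \cite{Em0}, that is, a system of eigenvalues of $\bT\times T$ on the Jacquet module $J_B(\Pi)$. Here $\delta_B$ is the modulus character.

\begin{hypothesis}[No companion points]\label{H}
If $w\in W$, $\mu\in X^*(T)$ and $(\fm,\phi_w|\theta|^{-1}\mu\delta_B)$ lies on the eigenvariety, then $\mu=\lambda$.
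\end{hypothesis}

Put $\htt:=X^*(T)\otimes E$. Suppose for simplicity that the weight map is \'etale at all the $x_w$; the definitions in \S~\ref{Sbr} do not require this. For $\nu\in\htt$, let $\partial_w(\nu)\in\fT:=(\fm/\fm^2)^\vee$ be the derivative of the Hecke eigenvalues at $x_w$ in the weight direction $w^{-1}\nu$. A \emph{gallery} of length $\ell$ is a sequence $w,\ ws_{i_1},\ \dots,\ ws_{i_1}\cdots s_{i_\ell}$ in which the word $s_{i_1}\cdots s_{i_\ell}$ is reduced. We call $\fm$ \emph{non-degenerate} if, along every gallery of length $\ell$, the images of the maps $\partial$ span a space of dimension $\dim T+\ell$.

The dual group $\widehat G\supset\widehat B=\widehat T\widehat N$ over $E$ produces similar data. Note that $\htt$ is the Lie algebra of $\widehat T$. Call a Borel subalgebra $\fh\subset\widehat\fg$ \emph{generic} if it is opposite to all the $\hb_w:=w\hb$. For such an $\fh$, let $P_w(\nu)$ be the unique element of $\fh\cap\hb_w$ congruent to $\nu$ modulo the nilradical of $\hb_w$. Finally, let $\varphi\in\widehat T(E)$ correspond to $\phi$.

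\begin{theorem}\label{Tmain}
(1) (Braid relations) Assume Hypothesis \ref{H}. There are vectors $\tau_{w,i}\in\fT$ with
\[
\partial_w(\nu)-\partial_{ws_i}(\nu)=\langle\nu,w\alpha_i^\vee\rangle\,\tau_{w,i}.
\]
The exterior products of the vectors $\tau$ along two galleries with the same ends are linearly dependent.

(2) (Local Galois representation) Assume moreover that $\fm$ is non-degenerate. There is a generic Borel subalgebra $\fh$, unique up to $\widehat T(E)$-conjugacy, admitting a linear injection $\fh\hookrightarrow\fT$ which carries $P_w$ to $\partial_w$ for all $w$. There is a crystalline representation
\[
\rho_{\fm,p}:\Gal_{\Q_p}\lra\widehat G(\overline E),
\]
unique up to conjugacy, with Frobenius $\varphi$, Hodge--Tate cocharacter $h$, and Hodge filtration stabilized by $\fh$.

(3) (Local-global compatibility) Let $\bG$ be a unitary group with $G=\GL_n$. Suppose that the Galois representation attached to $\fm$ is absolutely irreducible, and that all the refinements of its restriction $\rho$ to $\Gal_{\Q_p}$ are non-critical. Then Hypothesis \ref{H} holds, $\fm$ is non-degenerate, and $\rho_{\fm,p}\cong\rho$.
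\end{theorem}

The proof also gives information on $\Pi[\fm]$. Let $I_w:=(\Ind_{B^-}^G\phi_w|\theta|^{-1}\theta^{-1})^{\an}$, an irreducible principal series of singular weight $-\theta$.

\begin{theorem}\label{Tsplit}
Under the assumptions of Theorem \ref{Tmain} (2), and in particular under those of (3), $\bigoplus_{w\in W}I_w^{\oplus m}$ is a direct summand of $\Pi[\fm]\otimes L(h)^\vee$.
\end{theorem}

\begin{remark}
(1) When $\pi_p$ is Steinberg, Gehrmann defined automorphic $\mathcal L$-invariants for general groups, one for each simple root (\cite{Ge}), and Gehrmann--Rosso computed them from derivatives of Hecke eigenvalues (\cite{GR}). In the crystalline case, Ding proved for $\GL_n$ that the linear relations among the trianguline deformations of a given $\rho$ determine its Hodge filtration, and used this to find the filtration in $\Pi[\fm]$ (\cite{Di1}, \cite{Di2}; see \cite{BD}, \cite{He} for generalizations). For $\GL_n$, the uniqueness in Theorem \ref{Tmain} (2) is a form of his result. These works on the crystalline case start from a Galois representation. What we add is the \emph{existence} of the filtration when none is given.

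(2) Following Gouv\^ea--Mazur, Chenevier deduced from the genericity of the Hodge filtration that the branches of the infinite fern span a large tangent space (\cite{Ch}). Theorem \ref{Tmain} (2) is a converse. It shows in particular that at a non-degenerate point the branches span a space of dimension exactly $\dim B$.

(3) The two hypotheses of Theorem \ref{Tmain} (2) are the automorphic counterpart of non-criticality, as part (3) shows. We do not know how to verify them for $E_8$. We obtain no filtration at degenerate points, and we do not construct a global Galois representation.

(4) For $\GL_n$ and generic crystalline $\rho$, Ding conjectures that the translate of $\Pi[\fm]$ to the weight $-\theta$ is semisimple, and he proves in the patched setting that the $I_w$ are subrepresentations of it (\cite[\S~1]{Di3}). Theorem \ref{Tsplit} proves, in the non-critical case, that they split off as predicted.
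\end{remark}

The proof has two independent parts. Section \ref{S2} is linear algebra. The braid relations force certain triples of the $\tau_{w,i}$ to be collinear. By Menelaus' theorem the resulting ratios are compatible with each other, and we use them as Lusztig's coordinates (\cite{Lu}) of a flag. This is reminiscent of the classification of Gaudin subalgebras in \cite{AFV}.

Sections \ref{S3} and \ref{S4} prove the braid relations. All the $I_w$ embed in $\Pi[\fm]\otimes L(h)^\vee$. We write down an extension of $I_{ws_i}$ by $I_w$, and show that the Hecke operators act on it through $\tau_{w,i}$. Composing connecting maps along a gallery from $w$ gives a class in the cohomology of the Lie algebra of $B$ with coefficients in $I_w$. Its image in a Koszul complex of Hecke operators is the exterior product of the $\tau$'s. The relevant eigenspace of this cohomology is a line, so two galleries give proportional products.

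\section{Hodge filtrations and ferns}\label{S2}

\subsection{Ferns}

By a \emph{fern} we mean an $E$-vector space $\fT$ with linear maps $\kappa:\fT\to\htt$ and $\partial_w:\htt\to\fT$, for $w\in W$, such that $\kappa\partial_w=w^{-1}$ and
\begin{equation}\label{Efern}
\partial_w-\partial_{ws_i}=w\alpha_i^\vee\otimes\tau_{w,i}
\end{equation}
for some $\tau_{w,i}\in\fT$. Then $\tau_{ws_i,i}=\tau_{w,i}$ and $\kappa(\tau_{w,i})=\alpha_i$. We attach $\tau_{w,i}$ to the edge $\{w,ws_i\}$ of the Cayley graph of $W$, and we say that this edge has \emph{type} $i$.

A fern is \emph{non-degenerate} if the vectors $\tau$ along any gallery starting at any $w$ are linearly independent modulo $\partial_w(\htt)$. This is the condition of the introduction. A fern is \emph{braided} if the exterior products of the vectors $\tau$ along any two galleries with the same ends are linearly dependent.

A \emph{face} is a coset $w\langle s_i,s_j\rangle$ with $i\neq j$. It is a square or a hexagon. By the Coxeter presentation, the Cayley graph becomes simply connected when the faces are filled in. Summing \eqref{Efern} around a square shows that opposite edges carry the same vector. Let $\tau_1,\dots,\tau_6$ be the vectors around a hexagon, in cyclic order. The corresponding coroots have the form $\beta,\beta+\beta',\beta',-\beta,-\beta-\beta',-\beta'$, so summing \eqref{Efern} gives
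\begin{equation}\label{Ehex}
\tau_1-\tau_4=\tau_3-\tau_6=\tau_5-\tau_2.
\end{equation}

\begin{lemma}\label{Lhex}
In a braided fern, $\tau_1,\tau_3,\tau_5$ are linearly dependent for every hexagon.
\end{lemma}
\begin{proof}
Otherwise, applying $\kappa$, we see that $\tau_1,\tau_3,\tau_5,\tau_2$ are independent. By \eqref{Ehex}, the triples $(\tau_1,\tau_2,\tau_3)$ and $(\tau_6,\tau_5,\tau_4)$ then span two different spaces of dimension $3$. But they belong to two galleries with the same ends.
\end{proof}

A \emph{labelling} assigns a scalar $t_{w,i}\in E^\times$ to each oriented edge $w\to ws_i$, with $t_{ws_i,i}=-t_{w,i}$. It \emph{balances} a fern if, for every face and every $i$,
\begin{equation}\label{Ebal}
\sum_e t_e\tau_e=0,
\end{equation}
where $e$ runs through the cyclically oriented edges of type $i$ of the face. To \emph{rescale} a labelling is to multiply each $t_{w,i}$ by a non-zero constant depending only on $i$.

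In a non-degenerate fern, any two of $\tau_1,\tau_3,\tau_5$ lie on a gallery, so they are independent. Hence \eqref{Ebal} determines the ratios $t_{ws_j,i}/t_{w,i}$. A balancing labelling is therefore unique up to rescaling.

\subsection{The fern of a generic filtration}

Fix negative simple root vectors $f_i\in\widehat\fg$, and put $y_i(t):=\exp(tf_i)\in\widehat N^-$. A labelling is \emph{closed} if the ordered product of the $y_i(t_e)$ around each face is $1$.

For squares this says that opposite edges have opposite labels. For hexagons we may compute with lower unipotent matrices of size $3$. Let $a,b,z$ be the entries in positions $(2,1),(3,2),(3,1)$. Right multiplication by $y_1(t)$ sends $(a,b,z)$ to $(a+t,b,z+bt)$, and right multiplication by $y_2(t)$ sends it to $(a,b+t,z)$. So the condition on the labels $t_1,\dots,t_6$ is $t_1+t_3+t_5=t_2+t_4+t_6=0$ and $t_2t_3=t_5t_6$. Equivalently,
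\begin{equation}\label{Eclosed}
t_1+t_3+t_5=0,\qquad (t_4:t_6:t_2)=(t_1:t_3:t_5).
\end{equation}

Let $\fh$ be generic. There are unique $n\in\widehat N$ and $y_w\in\widehat N^-$ such that $n\fh=\hb^-$ and $n\hb_w=y_w\hb$. Since $\hb_w$ and $\hb_{ws_i}$ are in relative position $s_i$, we have $y_{ws_i}=y_wy_i(t_{w,i})$ for a closed labelling $t$.

\begin{proposition}\label{Pmodel}
(1) The map $\fh\mapsto t$ is a bijection from generic Borel subalgebras to closed labellings. Conjugation by $\widehat T(E)$ corresponds to rescaling.

(2) The maps $P_w$ make $\fh$ a non-degenerate fern, which is balanced by $t$.
\end{proposition}
\begin{proof}
(1) A closed labelling defines elements $y_w$, starting from the identity at $w=1$. Let $w_0$ be the longest element of $W$. Along a gallery from $1$ to $w_0$, consecutive subalgebras $y_w\hb$ are in relative positions $s_{i_1},s_{i_2},\dots$. As the word is reduced, $y_{w_0}\hb$ is opposite to $\hb$, and the intermediate terms are determined by the two ends. Write $y_{w_0}\hb=n\hb_{w_0}$ with $n\in\widehat N$. Every $w$ lies on such a gallery, so $y_w\hb=n\hb_w$ for all $w$. Then $t\mapsto n^{-1}\hb^-$ is the inverse map. Conjugation by $\widehat T(E)$ rescales $t$ through the simple roots of $\widehat G$. Every rescaling occurs, because the derived group of $G$ is simply connected.

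(2) Identify $\fh$ with $\hb^-$ by means of $n$, and let $\kappa$ be the projection to $\htt$. Then $P_w(\nu)=y_w(w^{-1}\nu)$. So \eqref{Efern} holds with
\[
\tau_{w,i}=y_w(\alpha_i+t_{w,i}f_i).
\]
Any gallery extends to one of length $\ell=\ell(w_0)$. The images of the $P_w$ along the latter contain a Cartan subalgebra and, for each edge $w\to ws_i$, their sum contains $y_wf_i$. Up to a translation, these last vectors are the partial derivatives of
\[
\mathbb G_m^\ell\lra\widehat N^-,\qquad (t_k)\longmapsto y_{i_1}(t_1)\cdots y_{i_\ell}(t_\ell).
\]
This map is an open immersion, since $y_i(t)\in\widehat Bs_i\widehat B$ for $t\neq0$ and the Bott--Samelson map is an isomorphism over the open cell. Hence the images span $\fh$, which proves non-degeneracy.

Equation \eqref{Ebal} is clear for squares. For a hexagon we use the coordinates above and the elementary matrices $e_{jk}$. For an edge of type $1$ with label $t$ starting at $(a,b,z)$, we find
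\[
t\tau=t\alpha_1+t(2a+t)e_{21}-tb\,e_{32}+t(z+ab+tb)e_{31}.
\]
This is the increment along the edge of $a\alpha_1+a^2e_{21}-z\,e_{32}+az\,e_{31}$. That expression is constant along edges of type $2$, so the increments sum to zero. The other type is symmetric.
\end{proof}

\subsection{Recovering the filtration}

\begin{proposition}\label{Pbal}
A non-degenerate braided fern has a balancing labelling.
\end{proposition}
\begin{proof}
By Lemma \ref{Lhex} and non-degeneracy, \eqref{Ebal} has a solution in $E^\times$ on each face, unique up to a scalar. Fix $i$. We obtain a prescribed value for each ratio $t_{ws_j,i}/t_{w,i}$, equal to $-1$ if $j=i$. A function $w\mapsto t_{w,i}$ with these ratios exists if their product around each face $w\langle s_j,s_k\rangle$ is $1$. So it suffices to find a balancing labelling on each coset $w\langle s_i,s_j,s_k\rangle$. Since opposite edges of a square carry the same vector, this is immediate unless the coset has type $A_3$.

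Identify such a coset with the set of orderings $abcd$ of $1,2,3,4$. Denote the vectors on the edges from $abcd$ to $bacd$, $acbd$ and $abdc$ by $x_{ab}$, $u_{ad}$ and $x'_{cd}$ respectively. We have $x_{ab}=x_{ba}$ and $x'_{cd}=x'_{dc}$.

\emph{The outer types.} The vectors $x_{12},x_{23},x_{34}$ lie on the gallery
\[
1234,\ 2134,\ 2314,\ 3214,\ 3241,\ 3421,\ 4321,
\]
so they are independent. Each triple $x_{ab},x_{bc},x_{ca}$ satisfies a linear relation with non-zero coefficients. Choose non-zero multiples $v_1,v_2,v_3$ of $x_{12},x_{23},x_{34}$ with $v_1+v_2\in Ex_{13}$ and $v_2+v_3\in Ex_{24}$. Then
\[
x_{14}\in\langle v_1,v_2+v_3\rangle\cap\langle v_1+v_2,v_3\rangle=E(v_1+v_2+v_3).
\]
Put $q_a:=\sum_{k<a}v_k$. We get $q_b-q_a=t_{ab}x_{ab}$ with $t_{ab}\in E^\times$, and the labels $t_{ab}$ on the edges $abcd\to bacd$ satisfy \eqref{Ebal}. In the same way we get labels $t'_{cd}$ for the edges $abcd\to abdc$.

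\emph{The middle type.} By \eqref{Ehex} there are vectors $g_d$, $g'_a$ such that
\begin{equation}\label{Emid}
u_{ad}=x_{bc}+g_d=x'_{bc}+g'_a\qquad\text{for all orderings }abcd.
\end{equation}
Applying $\kappa$ to the $q_a$, we can write $t_{ab}=\mu_b-\mu_a$ with $\mu_a\in E$. The relation
\[
t_{12}t_{34}+t_{13}t_{42}+t_{14}t_{23}=0
\]
is an identity in the $\mu_a$. Differentiating it in the direction $(q_a)$ gives
\[
t_{12}t_{34}(x_{12}+x_{34})+t_{13}t_{42}(x_{13}+x_{24})+t_{14}t_{23}(x_{14}+x_{23})=0.
\]
The same holds for $t'$ and $x'$. By \eqref{Emid}, $x'_{bc}+x'_{ad}-x_{bc}-x_{ad}=\frac12\sum_k(g_k-g'_k)$ does not depend on the ordering. So both affine relations hold for the three vectors $x_{ab}+x_{cd}$. These are not all equal, because the coefficients of $v_1$ in $x_{12}+x_{34}$ and $x_{13}+x_{24}$ are $1/t_{12}\neq1/t_{13}$. Hence the two relations are proportional.

Putting $r_{ab}:=t_{ab}/t'_{ab}$, we have shown that $r_{12}r_{34}=r_{13}r_{24}=r_{14}r_{23}$. Therefore $r_{ab}=Ck_ak_b$, where
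\[
C=r_{12}r_{13}/r_{23},\qquad k_1=1,\qquad k_b=r_{1b}/C\quad(b>1).
\]
Give the edge $abcd\to acbd$ the label
\[
k_d\,t_{bc}=(Ck_1k_2k_3k_4/k_a)\,t'_{bc}.
\]
By \eqref{Emid}, the first expression shows that \eqref{Ebal} holds on the hexagons with fixed $d$. The second shows that it holds on those with fixed $a$.
\end{proof}

\begin{theorem}\label{Tfern}
Let $\fT$ be a non-degenerate braided fern. There are a generic $\fh$ and an injection $\fh\hookrightarrow\fT$ carrying $P_w$ to $\partial_w$ for all $w$. Moreover, let $\fh'$ be generic, with maps $P'_w$. If there is a linear map $\fh'\to\fT$ carrying $P'_w$ to $\partial_w$, or a linear map $\fT\to\fh'$ carrying $\partial_w$ to $P'_w$, then $\fh'$ is $\widehat T(E)$-conjugate to $\fh$.
\end{theorem}
\begin{proof}
Let $t$ balance $\fT$. On a hexagon, applying $\kappa$ to \eqref{Ebal} gives $t_1+t_3+t_5=0$. By \eqref{Ehex} we then have $t_1\tau_4+t_3\tau_6+t_5\tau_2=0$, so \eqref{Eclosed} holds. Thus $t$ is closed. By Proposition \ref{Pmodel} it comes from a generic $\fh$, which it balances.

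Fix a gallery from $1$ to $w_0$. Its vectors $\tau$ form a basis of $\fh$ modulo $P_1(\htt)$. So there is a unique linear map $\fh\to\fT$ which carries $P_1$ to $\partial_1$ and matches the vectors $\tau$ on this gallery. It is injective by non-degeneracy. In both ferns, the vectors on one half of a face are given by the same linear formulas in those on the other half, by \eqref{Ehex} and \eqref{Ebal}. Any two reduced words for $w_0$ are related by braid moves, and every edge lies on a gallery from $1$ to $w_0$. Hence the map matches all the vectors $\tau$, and it carries each $P_w$ to $\partial_w$.

For the last assertion, a labelling which balances the source of such a map also balances its target. So the labelling of $\fh'$ is a rescaling of $t$.
\end{proof}

\subsection{Weak admissibility}

The element $\varphi$ is defined by $\xi(\varphi)=\phi(\xi(p))$ for $\xi\in X^*(\widehat T)=X_*(T)$. It is regular. Let $\fh$ be generic. For an algebraic representation $V$ of $\widehat G$, let $D(V)$ be $V$ equipped with the operator $\varphi$ and with the decreasing filtration of type $-h$ stabilized by $\fh$. For each $w$, this filtration is split by a $w\widehat Nw^{-1}$-conjugate of the cocharacter $-wh$.

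\begin{lemma}\label{Lwa}
Suppose that $\val\eta_w(\xi(p))\geq0$ for all $w\in W$ and all dominant $\xi\in X_*(T)$. Then $D$ comes from a crystalline representation $\Gal_{\Q_p}\to\widehat G(\overline E)$, unique up to conjugacy.
\end{lemma}
\begin{proof}
A line in $V$ stable under $w\widehat Bw^{-1}$ has weight $w\xi$ with $\xi$ dominant. Its Newton and Hodge numbers satisfy
\[
t_N-t_H=\val\phi_w(\xi(p))+\langle h,\xi\rangle=\val\eta_w(\xi(p))\geq0.
\]
Applying this to $\det V$ and its inverse shows that $t_N=t_H$ on $D(V)$.

The Harder--Narasimhan filtrations of the $D(V)$ are compatible with tensor products (\cite{To}), so their common stabilizer is a parabolic subgroup. It contains the regular element $\varphi$, hence $\widehat T$, hence some $w\widehat Bw^{-1}$. The determinant of the first step is therefore a line as above, and cannot destabilize. So all the $D(V)$ are weakly admissible. We conclude by \cite{CF} and the Tannakian formalism.
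\end{proof}

\section{Locally analytic principal series of singular weight}\label{S3}

\subsection{Preliminaries and notation}

Let $\varepsilon(x):=x|x|$, and choose $\log p=0$. Lie algebras are taken over $E$. Write $I(U):=(\Ind_{B^-}^GU)^{\an}$, with $G$ acting by right translation. Put $\delta_w:=\phi_w\cdot(\varepsilon\circ\theta)^{-1}$, so that $I_w=I(\delta_w)$ and $\eta_w=\delta_wh$.

Let $\cO$ be the universal deformation ring of the trivial character $T\to E^\times$. Let $\Lambda=E[[\ft]]\subset\cO$ be the subring parametrizing the weight, with maximal ideal $\fm_\Lambda$. The letter $A$ denotes an Artinian quotient of $\cO$, with character $\chi_A$. We call $A$ \emph{unramified} if $\fm_\Lambda A=0$. Put
\[
I_{w,A}:=I(\delta_w\cdot(\chi_A\circ w)).
\]
For a compact open subgroup $N_0\subset N$, let $1_{N_0}\in I_{w,A}$ be the function supported on $B^-N_0$ and equal to $1$ on $N_0$. We use two known results.

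\medskip\noindent
\textbf{(A)} (\cite[Thm.~0.13]{Em2}) Let $X$ be a very strongly admissible representation of $G$. This means that $X$ is admissible and that, as a representation of a compact open subgroup, it injects continuously into an admissible Banach representation. Then evaluation at $1_{N_0}$ is a bijection
\[
\Hom_G(I_{w,A},X)\xrightarrow{\ \sim\ }\Hom_T\big(\delta_w\delta_B(\chi_A\circ w),J_B(X)\big).
\]
Indeed the Verma module of highest weight $-\theta$ is simple. So every map is balanced in the sense of \emph{loc.\ cit.}, and the subrepresentation of $I_{w,A}$ considered there is all of $I_{w,A}$.

\medskip\noindent
\textbf{(B)} (\cite{OS}) For $\mu\in X^*(T)$, the representation $I(\phi_w|\theta|^{-1}\mu)$ has finite length and an irreducible socle $C_w(\mu)$, whose Jacquet module contains $\phi_w|\theta|^{-1}\mu\delta_B$. Its other constituents are of the form $C_w(\mu')$ with $\mu'<\mu$. We have $C_w(\lambda)=\pi_{\alg}$ and $C_w(-\theta)=I_w$. This uses our assumptions on $\phi$, which make the smooth inductions to all Levi subgroups irreducible.

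\subsection{Extensions}

Fix $w\in W$ and a simple root $\alpha$, with reflection $s$. Let $P^-\supset B^-$ be the parabolic subgroup whose Levi subgroup $M$ has roots $\pm\alpha$. Put $B_M:=B\cap M$, and let $u^+,\alpha^\vee,u^-$ be an $\mathfrak{sl}_2$-triple. A superscript $M$ denotes principal series of $M$.

For $\GL_2(\Q_p)$, extensions between two principal series of the following kind are well known (\cite{Co}, \cite{Ko}). We need them in families and in explicit form.

Let $\delta:=\delta_{ws}\cdot(\chi_A\circ ws)$. Write $\delta(\alpha^\vee(x))=\omega(x)x^{\epsilon-1}$, where $\omega$ is unramified, $\epsilon\in A$ is nilpotent, and $x^\epsilon=\exp(\epsilon\log x)$. Restriction to the root subgroup identifies $I^M_{ws,A}$ with a space of locally analytic functions $\Q_p\to A$, namely those equal to $\omega(x)x^{\epsilon-1}g(1/x)$ near $\infty$, with $g$ analytic at $0$. Let $J$ be the direct sum of this space and of the free $A$-module generated by
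\[
\Phi_0:=\omega(x)1_{|x|>1},\qquad \Phi_1:=\Phi_0\sum_{k\geq1}\epsilon^{k-1}(\log x)^k/k!.
\]
Let the root subgroup act on $J$ by translations, and let $T$ act by $(t\Phi)(x)=\delta(t)\alpha(t)\Phi(\alpha(t)^{-1}x)$. This is a locally analytic representation of $B_M$. Differentiating term by term near $\infty$, we see that $\Phi\mapsto\Phi'$ is an equivariant surjection $J\to I^M_{ws,A}$, with kernel $\mathcal C_c^\infty(\Q_p,A)\oplus A\Phi_0$.

Since $\phi_{ws}(\alpha^\vee(p))\neq1$, the element $p-\omega(p)$ is a unit. So the Haar integral extends to this kernel by
\[
\int\Phi:=(p-\omega(p))^{-1}\int\big(\Phi(px)-\omega(p)\Phi(x)\big)\,dx.
\]
The extension is still invariant under translations and homogeneous under dilations. It is continuous, since the kernel is a union of finite dimensional spaces with the inductive limit topology. Putting $\overline J:=J/\ker\int$, we obtain an exact sequence of representations of $B_M$
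\[
0\lra\delta\cdot(\varepsilon\circ\alpha)\lra\overline J\lra I^M_{ws,A}\lra0.
\]

Induce this sequence from $B_M$ to $M$, and pull it back along the natural map $I^M_{ws,A}\to\Ind_{B_M}^MI^M_{ws,A}$. The $s$-conjugate of $\delta\cdot(\varepsilon\circ\alpha)$ is $\delta_w\cdot(\chi_A\circ w)$. So we get an extension of strongly admissible representations
\[
0\lra I^M_{w,A}\lra V_A^M\lra I^M_{ws,A}\lra0.
\]
It comes with a $B_M$-equivariant map $\mathrm{ev}:V^M_A\to\overline J$, whose restriction to $I^M_{w,A}$ is evaluation at a representative $\dot s$ of $s$. Inducing from $P^-$ to $G$ gives
\begin{equation}\label{EV}
0\lra I_{w,A}\lra V_A\lra I_{ws,A}\lra0.
\end{equation}
These sequences are $A$-linear and compatible with passing to quotients of $A$.

Let $L:=L(h)$, and let $L_M$ be its quotient which is the irreducible representation of $M$ of highest weight $h$. Projection to the highest weight line gives a surjection
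\[
\mathrm{pr}:I^M_{w,A}\otimes L_M\lra I^M(\eta_w).
\]
Fix a positive definite $W$-invariant rational form on $X^*(T)$. Let $c\in Z(\fg)$ be the element acting by $|\mu+\theta|^2-|h|^2$ on modules of highest weight $\mu$. The same formula defines a central element $c$ for $M$, and parabolic induction intertwines the two.

\begin{lemma}\label{Lcas}
If $A$ is unramified, then $\mathrm{pr}$ is non-zero on $(I^M_{w,A}\otimes L_M)\cap c(V^M_A\otimes L_M)$.
\end{lemma}
\begin{proof}
Let $k:=\langle h,\alpha^\vee\rangle\geq1$. Let $\mathcal P\subset I^M_{ws,A}$ be the space of polynomials on $\Z_p$ with coefficients in $E$, extended by zero. It is the Verma module of highest weight $-1$ for $\mathfrak{sl}_2$. On $\mathcal P\otimes L_M$, the operator $u^+$ is surjective, $u^-$ is injective, and $c$ is a non-zero multiple of $(\alpha^\vee+1)^2+4u^-u^+-k^2$.

Let $v\in\mathcal P\otimes L_M$ be a non-zero vector of the highest weight $k-1$. Choose $y$ of weight $-k-1$ with $u^+y=(u^-)^{k-1}v$. Then $cy$ is a non-zero multiple of $(u^-)^kv$, so it is non-zero and killed by $u^+$. As an $L_M$-valued function on $\Z_p$, it is therefore $x\mapsto\exp(-xu^+)e$, where $e\neq0$ has weight $-k$. Let $l:L_M\to E$ be the linear form which kills $u^+L_M$ and sends $e$ to $1$. Then $(1\otimes l)(cy)=1_{\Z_p}$.

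Lift $y$ to $\tilde y\in V^M_A\otimes L_M$. The vector $z:=u^+c\tilde y=cu^+\tilde y$ lies in the intersection of the statement. The element $(\mathrm{ev}\otimes l)(c\tilde y)\in\overline J$ is the class of a primitive of $1_{\Z_p}$, and $u^+$ acts on $\overline J$ by differentiation. Hence
\[
(\mathrm{ev}\otimes l)(z)=\int1_{\Z_p}\neq0.
\]
This is a non-zero multiple of the value of $\mathrm{pr}(z)$ at $\dot s$.
\end{proof}

\subsection{Cohomology groups}

If $V$ is a locally analytic representation of a $p$-adic Lie group, then the group acts smoothly on the cohomology of its Lie algebra with coefficients in $V$. This follows by summing Cartan's homotopy formula over the exponential series. Recall also that taking $N$-coinvariants is exact on smooth representations. For a representation, or a bounded complex of representations, of $B$ we put
\[
\sH^j(V):=H^j(\fb,V\otimes\theta)\otimes\theta^{-1}.
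\]
The next computation uses the Bruhat filtration, as in \cite{Sc} and \cite{Ha}. The singular weight makes it short.

\begin{proposition}\label{Pcoh}
As representations of $T$, $H^j(\fn,I_w)_N\cong\bigoplus_{\ell(v)=j}\delta_{wv}\delta_B$.
\end{proposition}
\begin{proof}
The space $I_w$ is the space of sections of a sheaf $\mathcal I$ on the profinite set $B^-\backslash G$, on which taking sections is exact. So $H^j(\fn,I_w)$ is the space of sections of the cohomology sheaf $\mathcal H^j$ of the complex $\wedge^\bullet\fn^\vee\otimes\mathcal I$. It is filtered by the spaces of compactly supported sections on the cells $B^-\backslash B^-vN$. Each of these is compactly induced from the stalk at $v$ (\cite[\S~2]{BZ}).

We compute this stalk. Let
\[
S_v:=\{\alpha>0:v\alpha<0\},\qquad\beta:=\sum_{\alpha\in S_v}\alpha=\theta-v^{-1}\theta.
\]
Let $\gamma\in\ft$ be such that $v\gamma$ is the sum of the positive coroots. Use the chart $n\mapsto B^-n\dot v$ near $v$, with root coordinates on $N$. The operator $\gamma+\theta(\gamma)$ commutes with the differential of $\wedge^\bullet\fn^\vee\otimes\mathcal I_v$. It is diagonal in the monomial basis, with eigenvalues in $\Z_{\leq0}$. Its kernel is the line spanned by the constant function times the exterior product indexed by $S_v$. It is bijective on the complementary subcomplex, because dividing the coefficients of a power series by integers of linear growth preserves convergence near $0$.

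On the other hand, $-\theta$ is fixed by the dot action of $W$. By the theorem of Casselman--Osborne (\cite{CO}), $\gamma+\theta(\gamma)$ is therefore nilpotent on the cohomology. So the stalk of $\mathcal H^j$ at $v$ vanishes unless $j=\ell(v)$, and then it is the character $(\delta_w\circ v)\beta^{-1}$ of $T$.

The stabilizer of $v$ in $N$ acts on this line by a $T$-invariant smooth character, hence trivially. The $N$-coinvariants of the compactly supported sections are thus given by integration over the cell. This multiplies the character of $T$ by $\delta_B|\beta|^{-1}$, and the result is $\delta_{wv}\delta_B$. These characters are distinct, so the filtration splits.
\end{proof}

\begin{corollary}\label{Cline}
The space $\sH^{\ell(v)}(I_w)_N$ is finite dimensional, and its generalized eigenspace for $\delta_{wv}\delta_B$ is a line.
\end{corollary}
\begin{proof}
Take $N$-coinvariants in the Hochschild--Serre spectral sequence for $\fn\subset\fb$. By the proposition, this character occurs only in the row $j=\ell(v)$. In total degree $\ell(v)$, only $H^0(\ft,-)$ of that row contributes.
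\end{proof}

\section{Braid relations and local-global compatibility}\label{S4}

We assume Hypothesis \ref{H} until \S~\ref{Slg}.

\subsection{The branches of the eigenvariety}\label{Sbr}

Fix a small compact open subgroup $K\subset G$ with an Iwahori decomposition, and write $B_0:=K\cap B=T_0N_0$. Then $\Pi|_K$ is a finite direct sum of copies of $\mathcal C^{\an}(K,E)$. The same holds for $X:=\Pi\otimes L^\vee$, on which $\bT$ acts through the first factor. This has the following standard consequences.

\medskip\noindent
\textbf{(C)} The dual of $X$ is free over the distribution algebra of $K$, so $X$ is injective among admissible locally analytic representations of $K$. By the Poincar\'e lemma, $\sH^j(X)=0$ for $j>0$. The functor $R\mapsto(\Pi\otimes R)^{B_0}$ is exact on finite dimensional locally analytic representations of $B$.

\medskip\noindent
\textbf{(D)} (Riesz decomposition, see \cite[\S~4.2]{Em1}) Let $t\in T$ be strictly dominant, let $U_t$ be its Hecke operator, and let $b\in E^\times$. Then $(\Pi\otimes R)^{B_0}$ is the topological direct sum of a finite dimensional space on which $U_t-b$ is nilpotent and a space on which it is bijective. In particular the generalized eigenspaces for $U_t$ are exact in $R$, and they are also those of the Jacquet module.

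\medskip
For a projective system $(Y_A)$, let $\cM(Y)$ be the part of $\varinjlim_A\Hom_G(Y_A,X)$ killed by powers of $\fm$. Put $\cM_w:=\cM(I_{w,\bullet})$ and $H_w:=\cM_w[\fm_\Lambda]$.

\begin{lemma}\label{LM}
The module $\cM_w$ is isomorphic to the generalized eigenspace of $J_B(\Pi)$ at $x_w$, and it is injective over $\Lambda$. Moreover $H_w=\Hom_G(I_w,X[\fm])$, and this space has dimension $m$.
\end{lemma}
\begin{proof}
By (A), $\cM_w$ is the generalized eigenspace of $J_B(X)$ at $(\fm,\delta_w\delta_B)$. It is injective over $\Lambda$ by the exactness in (D). As a representation of $B$, $L^\vee$ is filtered by the characters $\mu^{-1}$, for $\mu$ a weight of $L$. So $\cM_w$ is filtered by the generalized eigenspaces of $J_B(\Pi)$ at the points $(\fm,\delta_w\mu\delta_B)$. By Hypothesis \ref{H}, only $\mu=h$ contributes.

Thus $H_w$ is identified with a space of highest weight vectors of weight $\lambda$ in $\Pi$. For each simple root $\alpha$, the operator $(u^-)^{\langle h,\alpha^\vee\rangle}$ sends them into a generalized eigenspace which vanishes by Hypothesis \ref{H}. So they are locally algebraic. The locally algebraic vectors of $\Pi$ are classical automorphic forms, and they are semisimple under $\bT\times G$. As the $\phi_w$ are distinct, $H_w$ has dimension $m$, and both $\bT$ and $T$ act on it by scalars.
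\end{proof}

Let $\fm_1$ be the space of those $a\in\fm$ which, for every $w$, act on $\cM_w[\fm_\Lambda^2]$ as an element $a_w$ of $\ft=\fm_\Lambda/\fm_\Lambda^2$. We define
\[
\fT:=\fm_1^\vee,\qquad\partial_w(\nu)(a):=\nu(a_w).
\]
If the weight map is \'etale at all the $x_w$, then $\fm_1=\fm$ and these are the derivatives of the introduction. In general, Theorems \ref{Tmain} and \ref{Tsplit} are to be read with this definition.

The algebra $Z(\fg)$ acts on $J_B(\Pi)$ through the Harish-Chandra homomorphism. So $Z(\fg)\cap\fm\subset\fm_1$, and $z_w=w(z_1)$ for $z\in Z(\fg)\cap\fm$. As $h$ is regular, the map $z\mapsto z_1$ is onto $\ft$. The transpose of a section of it is a map $\kappa:\fT\to\htt$ with $\kappa\partial_w=w^{-1}$. For the element $c$ we have $\nu(c_w)=2(h,w^{-1}\nu)$, whence
\begin{equation}\label{Ec}
c_w-c_{ws_i}=2(h,\alpha_i)\,w\alpha_i^\vee\neq0.
\end{equation}

\subsection{Adjacent refinements}

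Let $s=s_i$, and let $V=(V_A)$ be as in \eqref{EV}.

\begin{lemma}\label{Lexact}
The sequence $0\to\cM_{ws}\to\cM(V)\to\cM_w\to0$ is exact.
\end{lemma}
\begin{proof}
Only surjectivity needs proof. The spaces $\Hom_G(V_A,X)$ are finite dimensional by (A) and (D), so we may ignore the condition on $\fm$. Push out \eqref{EV} along a map $\iota:I_{w,A}\to X$, to get
\[
0\lra X\lra\widetilde X\lra I_{ws,A}\lra0.
\]
By (C) this sequence splits over $K$. In particular $\widetilde X$ is very strongly admissible.

Let $\mathfrak a\subset E[T_0]$ be the annihilator of $1_{N_0}$. By the splitting, the preimage of $A1_{N_0}$ in $\widetilde X^{N_0}[\mathfrak a]$ is an extension of $A1_{N_0}$ by $X^{N_0}[\mathfrak a]$. It is stable under the Hecke operators of $T$. Applying (D) to $X^{N_0}[\mathfrak a]$, we see that $1_{N_0}$ lifts to a generalized eigenvector in $J_B(\widetilde X)$.

By (A), for some $A'\twoheadrightarrow A$ the projection $I_{ws,A'}\to I_{ws,A}$ then lifts to $\widetilde X$. So the pull-back of $\widetilde X$ to $I_{ws,A'}$ splits. This pull-back is the push-out of $V_{A'}$ along $\iota$. Hence $\iota$ extends to $V_{A'}$.
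\end{proof}

\begin{proposition}\label{Pstep}
The maps $\kappa$ and $\partial_w$ make $\fT$ a fern. Every non-zero $\iota\in H_w$ extends to a map $\tilde\iota:V_A\to X$, with $A$ unramified, such that
\[
a\tilde\iota=\tau_{w,i}(a)\,\iota'\qquad\text{for all }a\in\fm_1,
\]
where $\iota'\in H_{ws}$ is non-zero and independent of $a$.
\end{proposition}
\begin{proof}
As $\cM_{ws}$ is injective over $\Lambda$, the sequence of Lemma \ref{Lexact} has a $\Lambda$-linear section $\iota\mapsto\tilde\iota$. For $a\in\fm_1$, define $b_a:\cM_w\to\cM_{ws}$ by $b_a(\iota):=a\tilde\iota-\widetilde{a\iota}$. If $\iota\in H_w$, then $\tilde\iota$ is defined on $V_A$ for some unramified $A$, and $b_a(\iota)=a\tilde\iota$.

\medskip\noindent
\textbf{Claim:} $b_c$ is injective on $H_w$.

\noindent\textit{Proof of the claim.} Let $\iota\in H_w$ satisfy $c\tilde\iota=0$. The map $\tilde\iota$ corresponds to a map $j:V_A\otimes L\to\Pi$ which is killed by a power of $\fm$ and satisfies $j\circ c=0$. By (B) and Hypothesis \ref{H}, no $C_v(\mu)$ with $\mu\neq\lambda$ embeds in $\Pi[\fm]$. So $j$ factors through $\Ind_{P^-}^G(V^M_A\otimes L_M)$. For the same reason, its restriction to $I_{w,A}\otimes L$, which corresponds to $\iota$, factors through a map $j_0:I(\eta_w)\to\Pi[\fm]$.

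The image of $c$ on the admissible representation $V^M_A\otimes L_M$ is closed, and $j$ kills its parabolic induction. By Lemma \ref{Lcas}, $j_0$ kills the induction of a non-zero subrepresentation of $I^M(\eta_w)$. So it kills the socle $\pi_{\alg}$ of $I(\eta_w)$. The remaining constituents do not embed in $\Pi[\fm]$. Hence $j_0=0$ and $\iota=0$, which proves the claim.

\medskip
Since $a$ and $c$ commute, we have $b_ac+ab_c=b_ca+cb_a$. On $\cM_w[\fm_\Lambda^2]$ this reads
\[
(a_w-a_{ws})\,b_c=(c_w-c_{ws})\,b_a.
\]
As $\cM_w$ is injective over $\Lambda$, multiplication gives a surjection $\cM_w[\fm_\Lambda^2]\to\Hom_E(\ft,H_w)$. Therefore
\[
(a_w-a_{ws})\otimes b_c=(c_w-c_{ws})\otimes b_a\qquad\text{in }\ft\otimes\Hom_E(H_w,H_{ws}).
\]
By the claim and \eqref{Ec}, $a_w-a_{ws}$ is a multiple $\tau_{w,i}(a)\,w\alpha_i^\vee$ of $w\alpha_i^\vee$. This is \eqref{Efern}. The last assertion holds with $\iota'=b_c(\iota)/(2(h,\alpha_i))$.
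\end{proof}

\subsection{Galleries}

A \emph{step} from $w$ to $w'$ with vector $\sigma\in\fT$ is a compatible system of extensions of $I_{w',A}$ by $I_{w,A}$, for unramified $A$, which has the property in Proposition \ref{Pstep} with $w'$ and $\sigma$ in place of $ws$ and $\tau_{w,i}$. Thus each edge gives a step with vector $\tau_{w,i}$.

For $0\neq\nu\in\htt$ there is also a step from $w$ to $w$ with vector $\partial_w(\nu)$. It is obtained by deforming the weight of $\chi_A$ to first order in the direction $\nu$. The required property follows from the injectivity of $\cM_w$ over $\Lambda$ and the definition of $\partial_w$.

Let $a_1,\dots,a_k\in\fm_1$. For $\sigma\in\fT$, write $\bar\sigma:=(\sigma(a_j))_j\in E^k$. Let $\mathcal K^\bullet:=\wedge^\bullet E^k\otimes X$ be the Koszul complex of the $a_j$.

For $w'\in W$, average over $B_0$, after twisting by $\theta$, and then apply the spectral projection given by (D). This defines a continuous $\bT$-linear retraction $\sH^0(X)\to H_{w'}$, where $T$ acts on $H_{w'}$ by $\delta_{w'}\delta_B$. It is $T$-equivariant. It is also $N$-invariant, because the average of $nx-x$ is killed by a power of $U_t$. Since $\sH^j(X)=0$ for $j>0$ and the $a_j$ kill $H_{w'}$, we obtain $B$-equivariant maps
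\[
\Psi:\sH^\ell(X[\fm])\lra\sH^\ell(\mathcal K^\bullet)=H^\ell\big(\wedge^\bullet E^k\otimes\sH^0(X)\big)\lra\wedge^\ell E^k\otimes H_{w'}.
\]

\begin{lemma}\label{Lchain}
Consider a chain of $\ell$ steps from $w$ to $w'$, with vectors $\sigma_1,\dots,\sigma_\ell$, and let $0\neq\iota\in H_w$. Then the image of $\Psi\circ\sH^\ell(\iota)$ contains $(\bar\sigma_\ell\wedge\dots\wedge\bar\sigma_1)\otimes\iota'$ for some non-zero $\iota'\in H_{w'}$.
\end{lemma}
\begin{proof}
Put $\iota_0:=\iota$. For $A$ unramified and large enough, let $V_1,\dots,V_\ell$ be the extensions given by the steps. We find successively maps $\tilde\iota_{j-1}:V_j\to X$ extending $\iota_{j-1}$, and non-zero $\iota_j$, such that $a\tilde\iota_{j-1}=\sigma_j(a)\iota_j$ for $a\in\fm_1$.

Splicing the extensions gives a resolution
\[
\mathcal R^\bullet=[V_1\to V_2\to\dots\to V_\ell\to I_{w',A}]
\]
of $I_{w,A}$, in degrees $0,\dots,\ell$. Map $\mathcal R^j$ to $\mathcal K^j$ by $(\bar\sigma_j\wedge\dots\wedge\bar\sigma_1)\otimes\tilde\iota_j$, where $\tilde\iota_\ell$ means $\iota_\ell$. This is a morphism of complexes, and on $I_{w,A}$ it is the composition $I_{w,A}\to I_w\xrightarrow{\iota}X[\fm]$.

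The vector $1_{N_0}\in\sH^0(\mathcal R^\ell)$ defines a class in $\sH^\ell(\mathcal R^\bullet)=\sH^\ell(I_{w,A})$. Its image in $\sH^\ell(I_w)$ is sent by $\Psi\circ\sH^\ell(\iota)$ to $\pm(\bar\sigma_\ell\wedge\dots\wedge\bar\sigma_1)\otimes\iota_\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tmain} (1) and (2)]
By Proposition \ref{Pstep}, $\fT$ is a fern. Consider two galleries from $w$ to $wv$, and put $\ell:=\ell(v)$. Choose the $a_j$ so that $\sigma\mapsto\bar\sigma$ is injective on the span of their vectors $\tau$, and fix $0\neq\iota\in H_w$. The map $\Psi\circ\sH^\ell(\iota)$ is $B$-equivariant, and $B$ acts on its target by $\delta_{wv}\delta_B$. By Corollary \ref{Cline}, its image has dimension at most one. By Lemma \ref{Lchain}, the two exterior products are then linearly dependent. This proves (1).

If $\fm$ is non-degenerate, Theorem \ref{Tfern} gives $\fh$ and its uniqueness. Let $t=\xi(p)$ with $\xi$ dominant. The operator $\sum_{n\in N_0/tN_0t^{-1}}nt$ does not increase the supremum norm on $\Pi^{N_0}$, and it has the eigenvalue $\eta_w(t)$. So $\val\eta_w(t)\geq0$, and Lemma \ref{Lwa} gives $\rho_{\fm,p}$.
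\end{proof}

\begin{proof}[Proof of Theorem \ref{Tsplit}]
Let $d:=\dim\fb$ and $0\neq\iota\in H_w$. Take the steps from $w$ to $w$ attached to a basis of $\htt$, followed by a gallery from $w$ to $ww_0$. By non-degeneracy, the $d$ vectors of this chain are independent. Choose $a_1,\dots,a_d$ so that their images form a basis of $E^d$. By Lemma \ref{Lchain}, $\Psi\circ\sH^d(\iota)\neq0$.

Now $\sH^d(Y)$ is a quotient of $Y\otimes\wedge^d\fb^\vee$ for any $Y$. So $\Psi$ gives a $B$-equivariant map
\[
\psi:X[\fm]\lra H_{ww_0}\otimes\wedge^d\fb\cong(\delta_w\circ w_0)^{\oplus m}
\]
with $\psi\iota\neq0$. This map is continuous. Indeed, the zig-zags in the double complex which compute it form a space of compact type. That space maps continuously to $H_{ww_0}$ and onto $X[\fm]$, and the open mapping theorem applies.

By Frobenius reciprocity we get a map $X[\fm]\to(\Ind_B^G\delta_w\circ w_0)^{\an}\cong I_w$ whose composition with $\iota$ is non-zero. By (B) and the case $j=0$ of Proposition \ref{Pcoh}, the $I_w$ are irreducible, pairwise non-isomorphic, and have only scalar endomorphisms. As $\iota$ was arbitrary, the map $\bigoplus_wH_w\otimes I_w\to X[\fm]$ has a retraction.
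\end{proof}

\subsection{Local-global compatibility}\label{Slg}

We prove Theorem \ref{Tmain} (3). Normalize the global Galois representation $\rho_\fm$ so that $\rho$ has Frobenius $\varphi$ and Hodge--Tate weights $h$. Choose a basis of Frobenius eigenvectors in $D_{\mathrm{cris}}(\rho)$, and let $\fh'$ be the stabilizer of the Hodge filtration. Non-criticality means that $\fh'$ is generic.

Since $\rho_\fm$ is absolutely irreducible, it spreads out to a family near each point of the eigenvariety above $\fm$. The eigenvariety is reduced and classical points accumulate at these points, so such a neighbourhood maps to the trianguline variety of \cite{BHS1}. We use two facts about that variety. First, it has no companion points above a non-critical refinement (\cite[Thm.~4.2.3]{BHS2}). This gives Hypothesis \ref{H}. Second, a tangent vector at the image of $x_w$ gives a deformation of $\rho$ which, after inverting the element $t$ of the Robba ring, is trianguline with the tautological parameter (\cite[\S~3.7]{BHS2}).

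Let $\mathfrak D$ be the finite dimensional space of first order deformations of $\rho_\fm$ unramified outside a fixed large finite set. The restriction to $\Gal_{\Q_p}$ of such a deformation is almost de Rham. Fontaine's nilpotent operator on its $D_{\mathrm{pdR}}$ preserves the filtration, and so defines a linear map $\mathcal N:\mathfrak D\to\fh'$. For a trianguline deformation, this operator also preserves the flag of the refinement, and it acts on the graded pieces by the derivatives of the weights (\cite[\S~3.3]{BHS2}). Hence, if $v$ is a tangent vector to the eigenvariety at $x_w$ with weight direction $w^{-1}\nu$, then
\[
\mathcal N(v)=P'_w(\nu).
\]

By absolute irreducibility and Chebotarev's theorem, the derivatives of traces of Frobenius elements at split primes span $\mathfrak D^\vee$. So there is a linear map $(\fh')^\vee\to\fm$, $l\mapsto a_l$, such that $v(a_l)=l(\mathcal N(v))$ for all such $v$. View $l\circ P'_w$ as an element of $\ft\subset\Lambda$. Then $a_l-l\circ P'_w$ has zero differential at $x_w$, so it lies in the square of the maximal ideal of $x_w$. That ideal kills $H_w$ by Lemma \ref{LM}, so its square kills $\cM_w[\fm_\Lambda^2]$.

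Therefore $a_l\in\fm_1$, and the transpose $\fT\to\fh'$ of $l\mapsto a_l$ carries $\partial_w$ to $P'_w$. The fern $\fh'$ is non-degenerate by Proposition \ref{Pmodel}, hence so is $\fT$. By Theorem \ref{Tfern}, $\fh'$ is $\widehat T(E)$-conjugate to $\fh$. The filtered $\varphi$-modules of $\rho$ and $\rho_{\fm,p}$ are thus isomorphic, and $\rho\cong\rho_{\fm,p}$.\qed

\begin{thebibliography}{BHS2}
\bibitem[AFV]{AFV} L.~Aguirre, G.~Felder, A.~Veselov, \emph{Gaudin subalgebras and stable rational curves}, Compos. Math. 147 (2011).
\bibitem[BZ]{BZ} I.~Bernstein, A.~Zelevinsky, \emph{Representations of the group $\GL(n,F)$, where $F$ is a non-archimedean local field}, Russian Math. Surveys 31 (1976).
\bibitem[BD]{BD} C.~Breuil, Y.~Ding, \emph{Hodge filtration and crystalline representations of $\GL_n$}, arXiv:2512.12153.
\bibitem[BHS1]{BHS1} C.~Breuil, E.~Hellmann, B.~Schraen, \emph{Une interpr\'etation modulaire de la vari\'et\'e trianguline}, Math. Ann. 367 (2017).
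\bibitem[BHS2]{BHS2} C.~Breuil, E.~Hellmann, B.~Schraen, \emph{A local model for the trianguline variety and applications}, Publ. Math. IH\'ES 130 (2019).
\bibitem[BG]{BG} K.~Buzzard, T.~Gee, \emph{The conjectural connections between automorphic representations and Galois representations}, in Automorphic forms and Galois representations, vol.~1, Cambridge, 2014.
\bibitem[CO]{CO} W.~Casselman, M.~S.~Osborne, \emph{The $\mathfrak n$-cohomology of representations with an infinitesimal character}, Compos. Math. 31 (1975).
\bibitem[Ch]{Ch} G.~Chenevier, \emph{On the infinite fern of Galois representations of unitary type}, Ann. Sci. \'ENS 44 (2011).
\bibitem[Co]{Co} P.~Colmez, \emph{La s\'erie principale unitaire de $\GL_2(\Q_p)$: vecteurs localement analytiques}, in Automorphic forms and Galois representations, vol.~1, Cambridge, 2014.
\bibitem[CF]{CF} P.~Colmez, J.-M.~Fontaine, \emph{Construction des repr\'esentations $p$-adiques semi-stables}, Invent. Math. 140 (2000).
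\bibitem[Di1]{Di1} Y.~Ding, \emph{$p$-adic Hodge parameters in the crystabelline representations of $\GL_3(\Q_p)$}, preprint, 2024.
\bibitem[Di2]{Di2} Y.~Ding, \emph{$p$-adic Hodge parameters in the crystabelline representations of $\GL_n$}, arXiv:2407.21237.
\bibitem[Di3]{Di3} Y.~Ding, \emph{Towards the wall-crossing of locally $\Q_p$-analytic representations of $\GL_n(K)$ for a $p$-adic field $K$}, arXiv:2404.06315.
\bibitem[Em0]{Em0} M.~Emerton, \emph{On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms}, Invent. Math. 164 (2006).
\bibitem[Em1]{Em1} M.~Emerton, \emph{Jacquet modules of locally analytic representations of $p$-adic reductive groups I}, Ann. Sci. \'ENS 39 (2006).
\bibitem[Em2]{Em2} M.~Emerton, \emph{Jacquet modules of locally analytic representations of $p$-adic reductive groups II. The relation to parabolic induction}, J. Inst. Math. Jussieu, to appear.
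\bibitem[Ge]{Ge} L.~Gehrmann, \emph{Automorphic $\mathcal L$-invariants for reductive groups}, arXiv:1912.05209.
\bibitem[GR]{GR} L.~Gehrmann, G.~Rosso, \emph{Big principal series, $p$-adic families and $\mathcal L$-invariants}, arXiv:2005.12799.
\bibitem[Ha]{Ha} J.~Hauseux, \emph{Extensions entre s\'eries principales $p$-adiques et modulo $p$ de $G(F)$}, J. Inst. Math. Jussieu 15 (2016).
\bibitem[He]{He} Y.~He, \emph{Toward $p$-adic Hodge parameters for potentially crystalline representations of $\GL_n$}, arXiv:2602.21063.
\bibitem[Ko]{Ko} J.~Kohlhaase, \emph{The cohomology of locally analytic representations}, J. Reine Angew. Math. 651 (2011).
\bibitem[Lu]{Lu} G.~Lusztig, \emph{Total positivity in reductive groups}, in Lie theory and geometry, Birkh\"auser, 1994.
\bibitem[OS]{OS} S.~Orlik, M.~Strauch, \emph{On Jordan--H\"older series of some locally analytic representations}, J. Amer. Math. Soc. 28 (2015).
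\bibitem[Sc]{Sc} B.~Schraen, \emph{Repr\'esentations localement analytiques de $\GL_3(\Q_p)$}, Ann. Sci. \'ENS 44 (2011).
\bibitem[To]{To} B.~Totaro, \emph{Tensor products in $p$-adic Hodge theory}, Duke Math. J. 83 (1996).
\end{thebibliography}
\end{document}
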